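# Complexity of Approximate Inference with Bounded Potentials

Claude

*Autonomous unpublished manuscript*

## Abstract

When potentials are unrestricted, treewidth decides which graph structures allow efficient inference. We ask what takes its place when the potentials have bounded dynamic range and an approximate answer is acceptable. The answer is the treewidth that survives percolation. Let $w_p(G)$ be the expected treewidth after each edge of an $n$-vertex graph $G$ is kept with probability $p$. If $w_p=n^{o(1)}$ on a class of graphs for every $p<1$, then approximate inference on the class takes time $2^{n^\varepsilon}$ for every fixed alphabet, range and $\varepsilon>0$. On every other class it is **NP**-hard, under non-uniform reductions, for some fixed alphabet and range. The proof rests on a duality between brambles and separators for percolation on arbitrary finite graphs.

## 1 INTRODUCTION

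A graphical model describes a joint distribution through potentials on the vertices and edges of a graph. The junction-tree method computes its partition function in time exponential in the treewidth. It is natural to ask whether any other feature of the graph can make this computation easy.

Chandrasekaran, Srebro and Harsha (2008) gave a negative answer for binary variables, assuming a polynomial grid-minor theorem that Chekuri and Chuzhoy (2016) later proved. Related lower bounds hold for large alphabets (Marx, 2010; Kwisthout et al., 2010) and for approximate counting (Bulatov and Živný, 2020). These reductions rely on hard constraints or arbitrarily strong potentials. Chandrasekaran et al. ended by asking about restricted potentials, in particular those of bounded dynamic range.

For exact inference this restriction changes little. Replacing each potential $\psi$ by $1+t(\psi-1)$ makes the partition function a polynomial in $t$, which can be interpolated from small values of $t$. For approximate inference it changes the answer. Replace each edge of a grid by a path of length $\ell$, with $\ell\to\infty$ slowly. The treewidth remains $n^{1/2-o(1)}$, but bounded interactions fade along the paths and approximation becomes easy. Decay of correlations is not the criterion either: a vertex adjacent to all others can destroy the decay while making inference only a constant factor harder.

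Much is known about particular models and families. There are algorithms under bounds on the degree or the connective constant (Weitz, 2006; Sinclair et al., 2017), and for planar graphs with spatial mixing (Yin and Zhang, 2013). There are hardness results for bounded-degree and planar graphs (Sly, 2010; Goldberg et al., 2015), in which the reduction chooses the graph. We know of no earlier classification of arbitrary graph classes. Closest in spirit is Häggström (2000), who showed that on infinite graphs of bounded degree, phase transitions in several spin systems are equivalent to a nontrivial percolation threshold.

**Main result** Approximate inference with bounded alphabets and bounded potentials takes subexponential time on a class of graphs if and only if $w_p=n^{o(1)}$ on the class for every $p<1$. The "only if" direction assumes that 3-SAT has no circuits of size $2^{n^{o(1)}}$. Hardness holds on every individual graph with $w_p\ge n^{\Omega(1)}$, even for approximation within a factor $2^{n^{\Omega(1)}}$. No assumption is made on the degrees. The hardness result uses an alphabet whose size is constant but may exceed two.

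**Proof overview** A bounded potential cannot enforce equality along a long path, so graph minors no longer give reductions. We use instead *hubs*: vertex sets in which any two vertices stay connected under percolation with inverse-polynomial probability. Many pairwise touching hubs with little overlap form a bramble, and a bramble can simulate MAX-CUT. In the other direction, suppose that deleting a few vertices confines every percolation cluster to a small, predictable set. Then conditioning and recursion give an algorithm.

The main work is to prove that one of these two structures always exists. We maintain a set of terminals and shrink it by a polynomial factor in each of a constant number of rounds. In each round we group the terminals into sets that stay connected after a few deletions. A sharp-threshold argument shows that such sets can be chained over arbitrary distances. Either the chains form a bramble, or they are arranged with small treewidth and most terminals can be discarded.

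Several ingredients are adapted from earlier work. These are brambles (Seymour and Thomas, 1993; Grohe and Marx, 2009), sparse covers (Awerbuch and Peleg, 1990), counting arguments for sparse graphs (Nešetřil and Ossona de Mendez, 2012), protrusion decompositions (Bodlaender et al., 2016), and the use of well-linked clusters by Chekuri and Chuzhoy (2016). Probabilistic ideas are credited where they appear.

**Organization** Section 2 collects background, and Section 3 states the problem. Section 4 relates the two structures to inference, and Section 5 proves the duality between them. Section 6 derives the main results. Section 7 lists open questions.

## 2 BACKGROUND

### 2.1 GRAPHICAL MODELS AND INFERENCE

For a graph $G=(V,E)$ and an alphabet of size $q$, the partition function is

$$Z(\psi)=\sum_{x\in[q]^V}\prod_{v\in V}\psi_v(x_v)\prod_{e\in E}\psi_e(x_e).$$

Potentials are non-negative and rational. A potential has *range at most $R$* if it is positive and its maximum is at most $R$ times its minimum.

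### 2.2 COMPLEXITY ASSUMPTION

Our reductions use advice that depends on the graph, so we state lower bounds for circuits.

**Hardness hypothesis**: For some $c>0$ and all large $N$, 3-SAT on $N$ variables requires circuits of size $2^{N^c}$.

This is a non-uniform form of the statement that 3-SAT has positive power index (Stearns and Hunt, 1990). It is unaffected by the recently announced refutations of the exponential-time hypothesis, whose exponents are $N^{1-o(1)}$ (see MIT Hardness Group, 2026).

We reduce from the following problem. For some $\gamma>0$, it is **NP**-hard to estimate the maximum cut of an $N$-vertex cubic graph within $\gamma N$ (Alimonti and Kann, 2000).

### 2.3 TREEWIDTH AND MINORS

We write $|G|$ for the number of vertices. Two vertex sets *touch* if they intersect or are joined by an edge. The *overlap* of a family of sets is the largest number of members containing one vertex. Families may have repeated members. We use four facts.

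**(T1)** Treewidth at least $g^{c_0}$ forces a $g\times g$ grid minor, for an absolute constant $c_0$ and all $g\geq2$ (Chekuri and Chuzhoy, 2016).

**(T2)** There is $c_1>0$ such that, for fixed $\alpha\in(0,1/2)$ and large $k$, every $k$-vertex graph with at least $k^{1+\alpha}$ edges contains a subdivision of a clique on at least $k^{c_1\alpha}$ vertices. Its paths have length bounded in terms of $\alpha$ (Tomon, 2024, Theorem 1.1).

**(T3)** If $k$ connected sets in $G$ have overlap at most $c$, then at most $kc(\operatorname{tw}(G)+1)$ pairs of them touch. Indeed, replacing each bag by the sets that meet it gives a tree decomposition of the touching graph.

**(T4)** Given a tree decomposition, vertex weights of total $w$, and $m>0$, one can delete at most $2w/m$ bags so that each remaining component has weight at most $m$ and has its neighbors in at most two deleted bags. To see this, root the tree and charge each vertex to its highest bag. Repeatedly mark and cut off a lowest subtree of weight above $m$. Then close the marked roots under least common ancestors.

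### 2.4 PERCOLATION

In $G_p$ each edge is *open* independently with probability $p$. A *cluster* is a component of the open subgraph. We always take $1/2\le p<1$. Besides Harris's inequality, we use the following.

**(P1)** For an increasing event $A$ and $0<\theta\le1$, we have $\mathbb P_{p^\theta}(A)\ge\mathbb P_p(A)^\theta$ (Grimmett, 1999, Theorem 2.38).

**(P2)** For $0\le\tau<1$, the distribution on $\{\pm1\}^V$ proportional to $\prod_{uv\in E}(1+\tau\sigma_u\sigma_v)$ satisfies $\mathbb E[\sigma_u\sigma_v]\ge\mathbb P_\tau(u\leftrightarrow v)$ (Grimmett, 2006, Theorems 1.16 and 3.21).

**(P3)** Suppose $A$ is increasing and forcing any one edge to be closed lowers $\mathbb P_s(A)$ by at most $\beta$. Then

$$\frac{d}{ds}\ln\frac{\mathbb P_s(A)}{1-\mathbb P_s(A)}\ \ge\ h(s)\ln\frac1\beta,\qquad h(s)=\frac{c_2}{s(1-s)\ln\frac{2}{s(1-s)}},$$

where $c_2>0$ is absolute (Talagrand, 1994, Corollary 1.2).

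The next lemma turns an unlikely but resilient event into a nearly certain one. Its greedy step follows the coalition argument of Kahn et al. (1988).

**Lemma 2.1.** *For all $p$ and $\eta,C>0$ there is $p'<1$ such that the following holds for all $n\geq2$. Let $A$ be increasing, and suppose $\mathbb P_p(A\mid F\text{ closed})\ge n^{-C}$ for every set $F$ of at most $n^\eta$ edges. Then $\mathbb P_{p'}(A)\ge1-n^{-C}$.*

*Proof.* The integral of $h$ diverges at $1$, so we can choose $p'$ with $\eta\int_p^{p'}h>2C$. Suppose $\mathbb P_{p'}(A)<1-n^{-C}$. Lower $s$ continuously from $p'$ to $p$. Whenever closing some edge would lower the current probability of $A$ by at least $n^{-\eta}$, close that edge permanently.

The probability never rises, so at most $n^\eta$ edges are closed. Hence the probability stays in $[n^{-C},1-n^{-C}]$, and its log-odds fall by at most $2C\ln n$. By (P3) they fall by at least $\eta\ln n\int_p^{p'}h$, a contradiction. □

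## 3 PROBLEM STATEMENT

Call a class of graphs *easy* if, for all $q$, $R$ and $\varepsilon>0$, some randomized algorithm does the following. On each $n$-vertex member, for all potentials of range at most $R$, it finds $Z(\psi)$ within a factor $1+1/n$ with probability at least $2/3$. Its running time is $2^{n^\varepsilon}$ times a polynomial in the input length.

**Main Question**: Which classes of graphs are easy?

We answer this in terms of the *percolated treewidth*

$$w_p(G)=\mathbb E[\operatorname{tw}(G_p)].$$

From now on all input graphs have at most $n$ vertices, and $n$ is large in terms of all constants. Three definitions will be needed.

- A nonempty set $Y$ is a *$(p,\rho)$-hub* if any two of its vertices are joined by an open path inside $Y$ with probability at least $n^{-\rho}$. By (P1), it is then also a $(p^\theta,\theta\rho)$-hub.
- A *$p$-bramble of order $k$* is a nonempty family of pairwise touching $(p,1)$-hubs in which each vertex belongs to at most a $1/k$ fraction of the members.
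- A *$(p,r,a)$-separator* of $G$ is a set $S$ of at most $n^{26a}$ vertices with the following property. For each $v\notin S$, at most $|G|n^{-a}$ vertices are joined to $v$ in $(G-S)_p$ with probability at least $n^{-r}$.

## 4 PERCOLATION AND INFERENCE

### 4.1 SEPARATORS GIVE ALGORITHMS

We begin with a version of disagreement percolation (van den Berg and Maes, 1994). Vertex potentials are arbitrary in this subsection, provided none is identically zero.

**Lemma 4.1.** *Let the edge potentials have range at most $R$, let $p\ge1-1/R$, and let $v\in B\subseteq V$. The marginals of $x_v$ in the model on $G$ and in the model induced on $B$ differ in total variation by at most $\mathbb P_p(v\leftrightarrow V\setminus B)$.*

*Proof.* Rescale so that $\psi_e=1+\phi_e$ with $0\le\phi_e\le R-1$. Give a pair $(x,F)$, with $F\subseteq E$, the weight $\prod_u\psi_u(x_u)\prod_{e\in F}\phi_e(x_e)$. Given everything else, $e\in F$ has probability at most $p$. The induced model is obtained by setting $\phi_e=0$ for edges not inside $B$.

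Start with $A=V\setminus B$. While some unrevealed edge $e$ meets $A$, reveal whether $e\in F$ in both models, using one uniform variable $\xi_e$. Do this so that $\xi_e>p$ implies absence in both. If $\xi_e\le p$, add both ends of $e$ to $A$.

At the end, all edges leaving $A$ are absent in both models. So the variables outside $A$ have the same conditional law in both. Finally, $v\in A$ only if edges with $\xi_e\le p$ join $v$ to $V\setminus B$. □

**Lemma 4.2.** *Let $J=\lceil1/a\rceil$ and $r=J+4$. Suppose every induced subgraph of $G$ has a $(p,r,a)$-separator. Then $w_p(G)\le Jn^{26a}+1$. Moreover, for fixed $q$ and edge potentials of range at most $1/(1-p)$, a randomized algorithm finds $Z(\psi)$ within a factor $1+1/n$ in time $\exp(O(n^{26a}\log n))$ times a polynomial in the input length.*

*Proof.* In an induced subgraph $G'$, take a separator $S$, using all vertices if $|G'|\le n^{26a}$. For $v\notin S$, let $B_v$ be the set of vertices joined to $v$ in $(G'-S)_p$ with probability at least $n^{-r}$. Recurse on each $B_v$. There are at most $J$ levels and at most $n^J$ subgraphs in all.

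Except with probability $n^{J+2-r}$, at every stage each cluster of $(G'-S)_p$ lies inside some $B_v$. In that case $\operatorname{tw}(G_p)\le Jn^{26a}$. This proves the first claim.

The algorithm follows the same recursion and uses brute force when $|G'|\le n^{26a}$. It finds $S$ by trying all candidates and estimating every connection probability within $n^{-r}$ by sampling. Polynomially many samples make each estimate fail with probability at most $2^{-n^2}$. It puts $u$ in $B_v$ when the estimate is at least $2n^{-r}$, and accepts $S$ if every $|B_v|\le|G'|n^{-a}$. A true separator is accepted. For an accepted set, the cluster of $v$ leaves $B_v$ with probability at most $3n^{1-r}$.

Now sum over the assignments to $S$, absorbing each into the vertex potentials. Process the vertices of $G'-S$ in turn. Estimate the marginal of $v$ by $q$ recursive calls on $B_v$, one for each value of $x_v$, and fix $x_v$ to the value with the largest estimate. A call with an identically zero vertex potential returns zero. The partition function is the weight of the resulting assignment divided by the product of its conditional marginals.

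Each chosen estimate is at least $1/q$. By Lemma 4.1, relative error $\xi$ in the recursive calls therefore gives relative error $O(qn(\xi+n^{1-r}))$ in the result. After $J$ levels the error is $O(n^{-3})$. Each call makes $\exp(O(n^{26a}\log n))$ further calls, and all numbers can be rounded to $O(n)$ significant bits. □

### 4.2 BRAMBLES GIVE HARDNESS

Connections inside a hub may be polynomially weak. The next lemma finds a vertex from which they can be amplified. The proof adapts the differential inequality of Duminil-Copin and Tassion (2016).

**Lemma 4.3.** *Let a graph have vertex weights $\mu\ge0$, not all zero, and let $K_u$ denote the cluster of $u$. Let $v$ maximize $\mathbb E_p\,\mu(K_v)$, with maximum $\chi$. For $t\ge1$ and $p_t=1-(1-p)^t$,*

$$\mathbb P_{p_t}\big(\mu(K_v)\ge\chi/t^2\big)\ge1-e^{1-t}-1/t.$$

*Proof.* For $S\ni v$, let $K^S$ be the cluster of $v$ inside $S$. Let $\partial S$ be the set of edges $xy$ with $x\in S$ and $y\notin S$. Splitting an open path at its last vertex in $K^S$ gives

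$$\chi\le\mathbb E_p\,\mu(K^S)+p\chi\sum_{xy\in\partial S}\mathbb P_p(x\in K^S).\tag{1}$$

Percolate at $p_t$, and independently mark each vertex $x$ with probability $1-e^{-t\mu(x)/\chi}$. Let $M(t)$ be the probability that $K_v$ contains a mark. Let $\mathcal S$ be the set of vertices whose clusters contain none. The event $\mathcal S=S$ is independent of the edges inside $S$. With $\beta=-\ln(1-p)\ge p$, Russo's formula gives

$$M'(t)=\sum_{S\ni v}\mathbb P(\mathcal S=S)\Big[\beta\sum_{xy\in\partial S}\mathbb P_{p_t}(x\in K^S)+\frac{\mathbb E_{p_t}\mu(K^S)}{\chi}\Big].$$

By (1), each bracket is at least $1$. So $M'\ge1-M$, and $M(t)\ge1-e^{1-t}$. A cluster of weight below $\chi/t^2$ contains a mark with probability at most $1/t$, and the claim follows. □

**Lemma 4.4.** *For all $p$ and $0<\delta<1$ there are $\bar p<1$, $q$, $R$ and $\delta'>0$ such that the following holds whenever $G$ has a $p$-bramble of order $n^\delta$.*

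*(a) $w_{\bar p}(G)\ge n^{\delta/4}$.*

*(b) Suppose a circuit of size $s$ approximates $Z(\psi)$ on $G$ within a factor $2^{n^{\delta'}}$, for alphabet size $q$ and potentials of range at most $R$ from a fixed finite set. Then 3-SAT on $n^{\delta'}$ variables has circuits of size $s+\operatorname{poly}(n)$.*

*Proof.* Draw $N=\lceil n^{\delta/2}\rceil$ members $Y_1,\dots,Y_N$ of the bramble independently. A given vertex lies in $c=\lceil3/\delta\rceil$ or more of them with probability at most $(Nn^{-\delta})^c<1/n$. So we may assume that their overlap is at most $c$.

Put $\kappa=\delta/20$ and $\bar p=p^\kappa$. Each $Y_i$ is a $(\bar p,\kappa)$-hub. For $i\ne j$, fix $z_{ij}\in Y_i$ and $z_{ji}\in Y_j$ that are equal or adjacent.

(a) Fix a vertex of each $Y_i$ and take its cluster inside $Y_i$. By Harris's inequality, any two of these clusters touch in $G_{\bar p}$ with probability at least $n^{-2\kappa}/2$. Taking expectations in (T3) gives $w_{\bar p}(G)\ge(N-1)n^{-2\kappa}/(4c)-1\ge n^{\delta/4}$.

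(b) Let $g=\lfloor n^{\delta/4}\rfloor$. Form $N_0\ge n^{\delta/4}/2$ disjoint groups, each consisting of one hub called its *head* and $g$ hubs called *relays*. We index groups by their heads. In the head $Y_i$, let $\mu(z)$ count the relays $j$ of the group with $z_{ij}=z$. Let $v_i\in Y_i$ be given by Lemma 4.3 for $G[Y_i]$ at $\bar p$. Here $\chi\ge gn^{-\kappa}$.

For two groups $i,k$, form a graph $G_{ik}$ from disjoint copies of all their hubs. Add an edge between the copies of $z_{jj'}$ and $z_{j'j}$ for each pair $j,j'$ of these hubs. Percolate on $G_{ik}$ at $1-(1-\bar p)^t$.

With probability at least $1-2e^{1-t}-2/t$, each of $v_i$ and $v_k$ reaches, inside its head, the attachment points of at least $gn^{-\kappa}/t^2$ relays. Pair the relays reached on one side with those reached on the other. Each pair completes a connection with probability at least $n^{-2\kappa}/8$, independently of the others. Since $gn^{-3\kappa}\to\infty$, a large constant $t$ makes $v_i\leftrightarrow v_k$ as likely as we wish.

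Fix a rational $\theta<1$, to be chosen below. By (P2), there is a rational constant $\tau\in[(1+\theta)/2,1)$ such that the factors $1+\tau\sigma_u\sigma_{u'}$ on the edges of $G_{ik}$ give $v_i$ and $v_k$ correlation at least $(1+\theta)/2$. Introduce spins $x_i,x_k\in\{\pm1\}$ and the two factors $1+\tau x_i\sigma_{v_i}$ and $1-\theta x_k\sigma_{v_k}$. Summing out all the $\sigma$'s leaves

$$A_{ik}(1-\theta_{ik}x_ix_k),\qquad\theta^2\le\theta_{ik}\le\theta.$$

The rational numbers $A_{ik}$ have polynomial length and depend only on the fixed structure. We supply them as advice, together with that structure.

Let $\mathcal H$ be a cubic graph on at most $N_0$ vertices. By taking disjoint copies, assume it has at least $N_0/2$. Identify its vertices with groups, and use a separate copy of the above gadget for each edge.

This model can be placed on $G$. Store each copied spin at its original vertex, and store $x_i$ at $v_i$. Each vertex holds at most $4c$ spins, so $q=2^{4c}$ suffices, and unused spins contribute a known power of two. Each factor joins spins held at equal or adjacent vertices. So every potential is a product of boundedly many factors, and its range is bounded by a constant $R$.

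Let $u$ be the least number of edges of $\mathcal H$ left uncut by a bipartition. After division by the known constants, $Z(\psi)$ lies between $(1-\theta)^u$ and $2^{5N_0/2}(1-\theta)^u$. An approximation within a factor $2^{N_0}$ therefore determines $u$ within $4N_0/\log_2\frac1{1-\theta}$. For $\theta$ close to $1$ this is below $\gamma N_0/2$. For small $\delta'$, formulas on $n^{\delta'}$ variables reduce to such graphs $\mathcal H$. □

## 5 BRAMBLES VERSUS SEPARATORS

**Theorem 5.1.** *For all $p$, $r\ge1$ and $0<a<1$ there are $p'<1$ and $\eta>0$ such that, for large $n$, every graph on at most $n$ vertices has a $p'$-bramble of order $n^\eta$ or a $(p,r,a)$-separator.*

Fix $p,r,a$ and put $L=\lfloor n^a\rfloor$. We may assume $|G|>L^{26}$, since otherwise $V$ is a separator. We use the following conventions.

- A quantity is *bounded* if it is at most a constant depending on $p,r,a,\eta$.
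- It is *negligible* if it is at most $n^{f(\eta)}$, where $f$ depends only on $a$ and $f(\eta)\to0$ as $\eta\to0$. We write $x\lesssim y$ if $x/y$ is negligible.
- A family is *thin* if its overlap is negligible.
- A *$\rho$-hub* is a $(p,\rho)$-hub. A *hub* is a $\rho$-hub for some bounded $\rho$.

The number of estimates in the proof depends only on $a$. We choose $\eta$ so small that all negligible quantities that occur are at most $L^{1/10}$. We then choose $p'$ close to $1$, and finally $n$ large.

Assume that $G$ has no $p'$-bramble of order $n^\eta$. By (P1) and the choice of $p'$, we may use this in the following form.

**(A)** *A thin family of pairwise touching $(p'',\rho)$-hubs in $G$, where $p''<1$ and $\rho$ are constants arising in the proof, has negligible size.*

### 5.1 LIFTS AND HUBS

A *lift* of $G$ is a graph $\Gamma$ with a map $\pi:V(\Gamma)\to V(G)$ that sends edges to edges and has fibers of negligible size. In particular $|\Gamma|\le n^2$. An edge of $\Gamma$ is open exactly when its image is open. Hubs in $\Gamma$ are defined using these shared edge states.

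Harris's inequality still applies. So the union of a hub with any number of hubs touching it is a hub. Also, $\pi$ preserves hubs, touching and thinness.

**Lemma 5.2.** *For a thin family of hubs there is a negligible $D$, depending only on the bounds for the overlap and for $\rho$, such that any $k$ members include at most $Dk$ touching pairs.*

*Consequently, let $\mathcal A\cup\mathcal B$ be such a family. At most $|\mathcal A|$ members of $\mathcal B$ touch $2D$ or more members of $\mathcal A$, and they form at most $2D|\mathcal A|$ touching pairs with $\mathcal A$.*

*Proof.* Project to $G$. The family has at most $n^2$ members. Suppose $k$ of them include more than $n^\alpha k$ touching pairs. Then $k\ge n^\alpha$ and $n^\alpha k\ge k^{1+\alpha/2}$. By (T2), the touching graph contains a subdivided clique on at least $n^{c_1\alpha^2/2}$ branch vertices, with paths of bounded length.

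Assign the interior of each path to one of its ends, and unite the hubs assigned to each branch vertex. This gives pairwise touching hubs with no greater overlap. By (A) their number is at most $n^{f(\eta)}$, with $f$ independent of $\alpha$. So we can take $D=n^\alpha$ with $\alpha\to0$ as $\eta\to0$.

For the consequence, suppose $b$ such members form $e$ pairs with $\mathcal A$. Then $2Db\le e\le D(|\mathcal A|+b)$. □

Below, $D$ always denotes this number for the families under discussion.

For $X\subseteq V(\Gamma)$, define

$$d_X(u,v)=-\log_n\mathbb P_p(u\leftrightarrow v\text{ inside }X).$$

This satisfies the triangle inequality, and it can only increase when $X$ shrinks. Write $B(c,\rho)$ for its closed balls.

**Lemma 5.3.** *For $c\in X$ there is a $(2\rho+4)$-hub $I(c,\rho)$ with $B(c,\rho)\subseteq I(c,\rho)\subseteq B(c,\rho+2)$. Moreover, any $\rho$-hub can be ordered so that every initial segment is a $(2\rho+4)$-hub.*

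*Proof.* Start with $I=\{c\}$. As long as possible, add a vertex $y\in X\setminus I$ with $d_{I\cup\{y\}}(c,y)\le\rho+2$. At every stage $I$ is a $(2\rho+4)$-hub.

At the end, consider the first vertex outside $I$ on an open path from $c$. A union bound shows that the cluster of $c$ in $X$ leaves $I$ with probability less than $n^2n^{-\rho-2}$. Hence $B(c,\rho)\subseteq I$. For the last claim, take $X$ to be the given hub. □

**Lemma 5.4.** *Let $W\subseteq X$, let $\rho\ge1$ be bounded, and put $J=\lceil2/\eta\rceil$. There are centers $c\in W$ with radii $\rho_c\in\{30^j\rho:0\le j<J\}$ such that:*

1. *every vertex of $W$ lies in some $B(c,2\rho_c)$;*
2. *the balls $B(c,13\rho_c)$ form a thin family;*
3. *$|B(c,30\rho_c)\cap W|\le n^\eta|B(c,\rho_c)\cap W|$.*

*Proof.* Since $|W|\le n^2$, every $u\in W$ has a radius $\rho_u$ satisfying item 3. Classify $u$ by $\rho_u$ and by $\lfloor\log_2|B(u,\rho_u)\cap W|\rfloor$. In each class, choose a maximal set of centers whose balls $B(c,\rho_c)$ are disjoint. This gives item 1.

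Suppose a vertex lies in $B(c,13\rho_c)$ for several centers of one class. Their disjoint balls $B(c,\rho_c)$ all lie in the ball of radius $27\rho_c$ about any one of them. By item 3 there are at most $2n^\eta$ such centers. There are $O(J\log n)$ classes. □

Take $W=X$. The sets $I(c,3\rho_c)$ then form a thin family of hubs, and every ball of radius $\rho$ lies in one of them. So does every $\rho$-hub in $X$. We call this family a *$\rho$-cover* of $X$.

### 5.2 CORES

A *core* is a pair $(W,H)$, where $W\subseteq V(\Gamma)$ has size at least $L^4$ and $H\supseteq\pi(W)$ is a hub in $G$, with the following property:

> For every $K\subseteq V(G)$ with $|K|\le n^\eta$, some hub inside $H\setminus K$ contains $\pi(u)$ for all but at most $L^2$ vertices $u\in W$.

The *members* of the core are the vertices of $W$. A family of cores is thin if their sets $H$ form a thin family.

**Lemma 5.5.** *Let $W\subseteq X\subseteq V(\Gamma)$, let $\rho\ge1$ be bounded, and let $\sigma\ge L^4$. There are a set $S\subseteq X$ with $|S|\lesssim|W|/L$ and a thin family of $\lesssim|W|/\sigma$ cores $(W_c,H_c)$, with $W_c\subseteq W$ and $H_c\subseteq\pi(X)$, such that the following holds. If a $\rho$-hub in $X\setminus S$ contains at least $\sigma$ vertices of $W$, then all of them belong to a single $W_c$.*

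*Proof.* Let $b_j^S(u)$ count the vertices of $W\setminus S$ within distance $6\cdot30^j\rho$ of $u$ in $d_{X\setminus S}$. Put

$$\Phi(S)=\sum_{0\le j<J}\ \sum_{u\in W\setminus S}\ln b_j^S(u).$$

Choose $S$ to minimize $\Phi(S)+L|S|$. Then $L|S|\le\Phi(\emptyset)\le2J|W|\ln n$.

Apply Lemma 5.4 to $W\setminus S$ inside $X\setminus S$. Set

$$W_c=B(c,3\rho_c)\cap W,\qquad H_c=\pi(I(c,11\rho_c)),$$

and keep the centers with $|W_c|\ge\sigma$. Item 2 gives thinness and the bound on their number. Item 1 gives the assertion about $\rho$-hubs.

It remains to check the core property. Given $K$, let $K'=\pi^{-1}(K)\cap(X\setminus S)$, a set of negligible size. Before $K'$ is deleted, all pairs in $W_c$ are within distance $6\rho_c$. By item 3, each $u\in W_c$ has at most $n^\eta|W_c|$ vertices of $W$ within that distance.

Suppose that deleting $K'$ removes more than $L^2$ vertices of $W_c$ from the $6\rho_c$-ball of every $u\in W_c\setminus K'$. Then at least $|W_c|/2$ terms of $\Phi$ each fall by at least $L^2/(n^\eta|W_c|)$, and no term rises. So $\Phi$ falls by at least $L^2/(2n^\eta)>L|K'|$, contrary to the choice of $S$.

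Hence some $u$ loses at most $L^2$ of them. The hub $I(u,6\rho_c)$, formed in $X\setminus(S\cup K')$, lies inside $B(c,11\rho_c)$. Its projection is the required hub. □

### 5.3 REDUCING THE NUMBER OF TERMINALS

A *state* is a lift $\Gamma$ together with a set $U$ of *terminals*. A *piece* is a component of $\Gamma-U$, and its *ports* are the terminals adjacent to it. Put $\nu=L^{24}/|G|\le1$. The *load* of a set $Q$ of non-terminals is the number of terminals adjacent to $Q$, plus $\nu|Q|$.

To *split* a state, take an $(r+5)$-cover of $\Gamma-U$. Replace $\Gamma-U$ by disjoint copies of the subgraphs induced by its members, each joined to $U$ as before. The result is a lift with the same terminals. Its pieces are $\rho_0$-hubs, for a fixed bounded $\rho_0$, and the largest load of a piece does not increase. Cores whose members are terminals are unaffected.

Except with probability $n^{4-(r+5)}$, every cluster of $\Gamma-U$ has $d_{\Gamma-U}$-diameter at most $r+5$, and so lies in a member of the cover. Thus:

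**(S)** *With probability at least $1-n^{-r-1}$, there is a map from the old lift to the new one that commutes with the projections and sends open edges to open edges.*

**Proposition 5.6.** *Suppose a state has $N\ge L^{26}$ terminals and its pieces have load at most $m$, where $m\ge L^{22}$. By five splits and changes of the terminal set, one can reach a state with $\lesssim N/L$ terminals whose pieces have load $\lesssim m$.*

During the proof we *freeze* vertices. A frozen vertex becomes or remains a terminal and is kept to the end. The other terminals are *active*. We freeze $\lesssim N/L$ vertices in all, so there are never more than $2N$ terminals. The following operation is used twice.

**Lemma 5.7.** *Let $\sigma\ge L^4$, and suppose there are at most $2N$ terminals and all loads of pieces are at most $m$. By splitting twice and freezing $\lesssim N/L$ vertices, we can obtain a thin family of $\lesssim N/\sigma$ cores, each with at most $m$ members, all terminals, such that:*

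- *every piece is a $\rho_0$-hub of load at most $2m$;*
- *every piece either has fewer than $\sigma$ active ports, or has all its active ports in one core.*

*Proof.* Split, and call a piece *large* if it has at least $\sigma$ ports. Single terminals are hubs. By Lemma 5.2, the large pieces have $\lesssim N$ ports in total, counted with multiplicity. So there are $\lesssim N/\sigma$ large pieces. By Lemma 5.2 again, $\lesssim N/\sigma$ terminals are ports of $2D$ or more large pieces. Freeze these.

For each large piece $C$, let $W$ be its set of active ports and let $X=C\cup W$. These sets $X$ form a thin family. Apply Lemma 5.5 to each, with $\rho=\rho_0+2$, and freeze the resulting sets $S$. Each has size at most $m$, so loads at most double. Split again.

A new piece with at least $\sigma$ active ports is a copy of a $\rho_0$-hub in $C\setminus S$, for some large $C$. Together with its active ports, that hub forms a $(\rho_0+2)$-hub in $X\setminus S$. So those ports lie in one core. □

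*Proof of Proposition 5.6.*

**Step 1: bounding degrees.** Apply Lemma 5.7 with $\sigma=L^6$. Call an active terminal *weak* if it lies in no core. Every piece has fewer than $L^6$ weak ports.

Define the *degree* of a weak terminal $u$ as the sum of two quantities. The first is the number of terminals adjacent to $u$ or sharing a piece with it. The second is $\nu$ times the total size of the pieces at $u$. The degrees sum to $\lesssim L^6N$, for the following reasons.

- Pieces with at least $2D$ ports have $\lesssim N$ ports in total, by Lemma 5.2. They contribute $\lesssim L^6N$.
- Unite each terminal with its adjacent pieces that have fewer than $2D$ ports. This gives a thin family of hubs. By Lemma 5.2, edges between terminals and these pieces contribute $\lesssim N$.
- The size terms contribute at most $L^6\nu|\Gamma|\lesssim L^6N$.

Freeze the weak terminals of degree above $L^7$. Let $T$ be the set of the other weak terminals, and let $\Gamma_1=\Gamma-(U\setminus T)$.

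Suppose $Y$ is connected in $\Gamma_1$ and contains $k\ge1$ vertices of $T$. Its *shadow* consists of the vertices of $T$ that lie in $Y$ or are ports of a piece meeting $Y$. The shadow has size at most $k(L^7+1)$. Any connected set in $\Gamma_1$ that meets both $T$ and $Y$ contains a vertex of the shadow.

**Step 2: placing every active terminal in a core.** Put $\rho_1=2\rho_0+4$. Let $\rho'$ be such that $\rho_1$-covers consist of $\rho'$-hubs, and put $\rho_2=2\rho'+4$. All sets in this step lie in $\Gamma_1$.

Choose a maximal family of disjoint $\rho_2$-hubs, each containing exactly $L^{14}$ vertices of $T$. Call them *cells*. There are at most $N/L^{14}$ cells.

A *connector* is a $2\rho_1$-hub that contains between $1$ and $2DL^6$ vertices of $T$ and meets at least $2D$ cells. Choose a maximal family of disjoint connectors. By Lemma 5.2 it is no larger than the family of cells. Freeze the shadows of its members, a total of $\lesssim NL^{-14}L^6L^7=N/L$ vertices.

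A *probe* is a $\rho_1$-hub containing between $1$ and $L^6$ vertices of $T$, none frozen so far. Probes are disjoint from the chosen connectors. For a cell $A$, let $X_A$ be the union of the probes that meet $A$. No vertex lies in $2D$ of the sets $X_A$. Otherwise $2D$ probes through that vertex would unite to form a further disjoint connector.

It follows that $\lesssim N/L^{22}$ cells $A$ have $|X_A\cap T|>L^{22}$. Freeze the shadows of these cells, again $\lesssim N/L$ vertices.

The *regions* are the sets $X_A$ of the other cells, together with the members of a $\rho_1$-cover of the part of $\Gamma_1$ outside all cells. A member of this cover contains fewer than $L^{14}$ vertices of $T$, by Lemma 5.3 and the maximality of the cells. So the regions form a thin family, and each contains at most $L^{22}$ vertices of $T$. Every probe that still has no frozen vertex lies in a region.

Apply Lemma 5.5 to each region and its vertices in $T$, with $\rho=\rho_1$ and $\sigma=L^6$. Let $S$ be the union of the deleted sets, so $|S|\lesssim N/L$. Freeze $S\cap T$. Call the cores found in Steps 1 and 2 *primary*. They form a thin family of $\lesssim N/L^6$ cores, each with at most $m$ members.

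Let $T'$ consist of the vertices of $T$ that are neither frozen nor in a core. We claim:

$$\text{A }\rho_0\text{-hub that avoids }S\text{ and has all its terminals in }T'\text{ has fewer than }L^6\text{ terminals.}\tag{2}$$

Otherwise, by Lemma 5.3, it contains a probe with exactly $L^6$ terminals. This probe lies in a region and avoids $S$. So its terminals belong to a core, a contradiction.

Freeze each $u\in T'$ whose adjacent pieces contain more than $L^7$ vertices of $S$ in total. There are at most $|S|$ such $u$, since each piece has fewer than $L^6$ weak ports. Let $T''$ be the rest of $T'$. Freeze the vertices of $S$ that lie in pieces with a port in $T''$. Then remove $T''$ from the terminal set.

Consider a $\rho_0$-hub $Q$ consisting of non-terminals of the new state. If $Q$ misses $T''$, it lies in one former piece and has load at most $2m+L^7$. Otherwise every former piece that it meets has a port in $Q\cap T''$. Then $Q$ avoids $S$, and (2) bounds its load by $L^6(2L^7+1)$.

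Now split. All pieces have load at most $3m$, and every active terminal belongs to a primary core. Choose one such core for each active terminal and call it the terminal's *color*.

**Step 3: linking the cores.** Apply Lemma 5.7 with $\sigma=L^4$, and call the resulting $\lesssim N/L^4$ cores *secondary*. Loads are now at most $6m$, and all cores have at most $3m$ members. Call a piece *small* if it now has fewer than $L^4$ active ports.

A piece with a port of color $i$ projects to a hub touching $H_i$. By Lemma 5.2, $\lesssim N/L^6$ small pieces have active ports of $2D$ or more colors. Freeze all active ports of these pieces.

For a primary core $i$, let $V_i$ be the set of active terminals of color $i$. For a secondary core $i$, let $V_i$ be its set of active members. Assign each small piece to every color among its active ports. Assign each other piece that has an active port to a secondary core containing all its active ports.

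Let $P_i$ be the union of $V_i$ and the pieces assigned to $i$. Put $H_i^+=H_i\cup\pi(P_i)$. The sets $H_i^+$ form a thin family of hubs.

We define two kinds of *links* between cores.

- For distinct primary cores $i,j$, a link is a pair $u\in V_i$, $v\in V_j$ that are adjacent or share a small piece. The cores form a *thick* pair if they have $L^5$ disjoint links.
- For a primary core $i$ and a secondary core $j$, a link is a vertex of $V_i\cap V_j$. The cores form a thick pair if they have $L^3$ links.

For each pair of cores that is not thick, freeze the terminals in a maximal set of disjoint links. Linked cores have touching sets $H^+$. By Lemma 5.2, we freeze $\lesssim(N/L^6)L^5+(N/L^4)L^3\lesssim N/L$ vertices. Every link whose terminals are still active now belongs to a thick pair.

Let $\mathcal T$ be the graph on the cores whose edges are the thick pairs.

**Step 4: the graph $\mathcal T$ has negligible treewidth.** We show that two kinds of events have probability at least $1-n^{-3}$ at some constant $p_1<1$. In both cases we use Lemma 2.1. Given at most $n^\eta$ closed edges, let $K$ contain one end of each.

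*(i) For a core $i$: some cluster inside $H_i$ contains $\pi(u)$ for at least $L^3$ members $u$.*

The core property gives a hub in $H_i\setminus K$ containing the images of at least half of $W_i$. By (P1), at a suitable constant parameter any two of its vertices are joined inside it with probability at least $L^{-1/2}$. The cluster of a fixed vertex of this hub then captures at least $|W_i|L^{-1/2}/2$ members in expectation. With probability at least $L^{-1/2}/4$, it captures at least $|W_i|L^{-1/2}/4\ge L^3$ members. Lemma 2.1 applies.

*(ii) For a thick pair $i,j$ and fixed sets $A_i\subseteq W_i$, $A_j\subseteq W_j$ of size at least $L^3$: an open path inside $H_i^+\cup H_j^+$ joins $\pi(A_i)$ to $\pi(A_j)$.*

The core property gives hubs $Y_i\subseteq H_i\setminus K$ and $Y_j\subseteq H_j\setminus K$, which meet $\pi(A_i)$ and $\pi(A_j)$. Among the disjoint links, at most $2L^2$ have an end projecting outside the corresponding hub. For links of the first kind, at most $|\pi^{-1}(K)|L^4\lesssim L^4$ use a piece whose projection meets $K$. So some link has neither defect. Together with $Y_i$ and $Y_j$, it gives a hub that avoids $K$ and meets both sets. Lemma 2.1 applies.

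Now let $\mathcal C$ be a connected set in $\mathcal T$, and put $Y=\bigcup_{i\in\mathcal C}H_i^+$. Note that $|\mathcal C|\le n^2$. Take three independent percolations at $p_1$, where we may assume $p_1\ge p$.

By (i), the first provides, with probability $1-O(1/n)$, a set $A_i$ of at least $L^3$ members in each core of $\mathcal C$ whose images lie in one cluster inside $H_i$. Condition on these sets. By (ii), the second joins them along a spanning tree of $\mathcal C$ with probability $1-O(1/n)$. The third joins any two specified vertices of $Y$ to these clusters with probability at least $n^{-\rho}$ for some bounded $\rho$, since each $H_i^+$ is a hub. Thus $Y$ is a $(p'',\rho+1)$-hub for $p''=1-(1-p_1)^3$.

Suppose $\mathcal T$ has a $g\times g$ grid minor. The unions of row $k$ and column $k$, for $1\le k\le g$, give $g$ pairwise intersecting connected sets in $\mathcal T$ with overlap at most two. The corresponding sets $Y$ form a thin family. By (A), $g$ is negligible. By (T1), so is the treewidth of $\mathcal T$.

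**Step 5: discarding terminals.** Give each core $i$ a weight equal to $\nu|P_i|$ plus the number of frozen terminals adjacent to $P_i$. The first terms sum to $\lesssim L^{24}\le N/L$. The second terms sum to $\lesssim N/L$, by Lemma 5.2 applied to the frozen terminals and the sets $H_i^+$.

By (T4) there is a set $\Sigma$ of $\lesssim N/(Lm)$ cores such that each component of $\mathcal T-\Sigma$ has weight at most $m$ and a negligible number of neighbors. Let the new terminal set consist of the frozen vertices and the sets $V_i$ with $i\in\Sigma$. It has size $\lesssim N/L$.

Let $Q$ be a new piece. If it contains no former terminal, it is a former piece and has load at most $6m$. Suppose then that it contains one.

Call $i$ a *core of* an active terminal $u$ if $u\in V_i$. By Step 3 we have two facts.

- Every core of $u$ is equal or adjacent in $\mathcal T$ to the color of $u$.
- If active terminals are adjacent or share a former piece, then they have a common core or adjacent colors.

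No core of a former terminal in $Q$ belongs to $\Sigma$. Hence all these cores lie in one component $\mathcal K$ of $\mathcal T-\Sigma$, and $Q\subseteq\bigcup_{i\in\mathcal K}P_i$. So $\nu|Q|$ plus the number of frozen ports of $Q$ is at most $m$.

Let $v$ be any other port of $Q$. By the two facts, its color lies in $\mathcal K$ or is adjacent to $\mathcal K$. If the color is not in $\mathcal K$, it is in $\Sigma$. If it is in $\mathcal K$, then it is adjacent to a core of $v$ in $\Sigma$. Either way, $v\in V_j$ for a neighbor $j$ of $\mathcal K$. There are $\lesssim m$ such ports, so $Q$ has load $\lesssim m$. □

### 5.4 PROOF OF THE DUALITY

*Proof of Theorem 5.1.* Start with $\Gamma=G$, $U=V$ and $m=L^{22}$. Apply Proposition 5.6 until fewer than $L^{26}$ terminals remain, making all terminals active at the start of each round. Each round divides their number by at least $\sqrt L$, so there are $O(1/a)$ rounds. At the end, every piece has load $\lesssim L^{22}$, and hence size $\lesssim|G|/L^2$.

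Put $S=\pi(U)$, so $|S|\le n^{26a}$. By (S), with probability greater than $1-n^{-r}$ there is a map $\varphi:V(G)\to V(\Gamma)$ with $\pi\circ\varphi=\mathrm{id}$ that sends open edges to open edges. It sends each cluster of $(G-S)_p$ into a single piece.

For $v\notin S$, let $B_v$ be the projection of the pieces that meet $\pi^{-1}(v)$. Then $|B_v|\lesssim|G|/L^2$, so $|B_v|\le|G|n^{-a}$. Every vertex outside $B_v$ is joined to $v$ in $(G-S)_p$ with probability less than $n^{-r}$. Thus $S$ is a $(p,r,a)$-separator. □

## 6 MAIN RESULTS

**Theorem 6.1.**

*(a) For all $q$, $R$ and $\varepsilon>0$ there are $p<1$, $\delta>0$ and a randomized algorithm with the following property. On every $n$-vertex graph with $w_p(G)<n^\delta$, it finds $Z(\psi)$ within a factor $1+1/n$, with probability at least $2/3$, in time $2^{n^\varepsilon}$ times a polynomial in the input length. Edge potentials must have range at most $R$, and vertex potentials may be arbitrary.*

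*(b) For all $p<1$ and $\varepsilon>0$ there are $q$, $R$ and $\delta>0$ such that the following holds for every sufficiently large $n$-vertex graph with $w_p(G)\ge n^\varepsilon$. If a circuit of size $s$ approximates $Z(\psi)$ on $G$ within a factor $2^{n^\delta}$, for alphabet size $q$ and potentials of range at most $R$ from a fixed finite set, then 3-SAT on $n^\delta$ variables has circuits of size $s+\operatorname{poly}(n)$.*

*Proof.* Assume $\varepsilon<1$. Put $a=\varepsilon/30$ and $r=\lceil1/a\rceil+4$. A bramble in an induced subgraph of $G$ is also a bramble in $G$.

(a) Apply Theorem 5.1 with $p_0=\max(1/2,1-1/R)$ to obtain $p'$ and $\eta$. By Lemma 4.4(a), there is $p<1$ such that $w_p(G)<n^{\eta/4}$ rules out a $p'$-bramble of order $n^\eta$. Every induced subgraph then has a $(p_0,r,a)$-separator, and Lemma 4.2 gives the algorithm.

(b) Since $w_p$ is non-decreasing in $p$, assume $p\ge1/2$. By the first claim of Lemma 4.2, some induced subgraph has no $(p,r,a)$-separator. Theorem 5.1 gives a bramble of order $n^\eta$, and Lemma 4.4(b) applies. □

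This answers the Main Question.

**Corollary 6.2.** *Under the hardness hypothesis, a class of graphs is easy if and only if, for every fixed $p<1$, its $n$-vertex members satisfy $w_p(G)\le n^{o(1)}$. The "if" direction is unconditional.*

*Proof.* The "if" direction is Theorem 6.1(a). If the condition fails, then for some $p$ and $\varepsilon$ infinitely many members satisfy $w_p(G)\ge n^\varepsilon$. Take $q,R,\delta$ from Theorem 6.1(b).

A randomized algorithm with running time $2^{n^{\varepsilon'}}\operatorname{poly}(n)$ gives circuits of size $2^{O(n^{\varepsilon'})}$, by amplifying and fixing its random bits. For $\varepsilon'<c\delta$, the resulting circuits for 3-SAT contradict the hypothesis. □

## 7 CONCLUSION

With bounded potentials, large treewidth makes approximate inference hard exactly when polynomially much of it survives the random failure of a small constant fraction of the edges. One parameter thus accounts for the tractability that comes from tree structure, from decay of correlations, and from their combinations.

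Three questions remain. First, our reduction stores several spins at a vertex because the hubs overlap. Hardness with binary variables would seem to need a percolation analogue of the grid-minor theorem with disjoint branch sets. Second, the dichotomy separates time $2^{n^{o(1)}}$ from time $2^{n^{\Omega(1)}}$, and does not identify the classes with polynomial-time algorithms. Third, it quantifies over all bounded ranges. Locating the threshold for one fixed range on an arbitrary graph class is open.
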